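\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\hc}{\mathrm{H}_{\mathrm{c}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\lloc}{L^2_{\mathrm{loc}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\bullet}
\newcommand{\inv}{^{-1}}
\newcommand{\lra}{\longrightarrow}
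\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ind}{Ind}

\title{The cohomology of ergodic actions below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the real cohomology of all ergodic probability measure preserving actions of higher rank simple groups and of their lattices, in every degree below the rank. It is the continuous cohomology of the ambient group. No integrability is assumed.

With circle coefficients, the cohomology of the action agrees in this range with that of the acting group, up to countable groups. In particular, the second cohomology is countable for every ergodic action of $\SL_n(\ZZ)$ when $n\geq 4$. It is trivial for some free ergodic actions when $n\geq 5$.
\end{abstract}
\maketitle

\section{Introduction}

Let a countable group $\Gamma$ act on a standard probability space $X$, preserving the measure. Given a Polish abelian group $E$, the \emph{cohomology of the action} is $\hh^\bu(\Gamma, L^0(X,E))$, where $L^0(X,E)$ consists of all classes of measurable maps $X\to E$. Feldman and Moore showed that for free actions it depends only on the orbit equivalence relation. They also showed that, for the circle $E=\TT$, the second cohomology classifies the Cartan inclusions of von Neumann algebras which give rise to this relation~\cite{FM}.

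In degree one, property~(T) has well-known consequences: for every ergodic action, the real cohomology vanishes and the circle-valued cohomology is countable~\cite{Schmidt, Zimmer, Moore82}. The problem of computing the higher degrees goes back to Feldman and Moore and was raised again by Popa~\cite[\S6.6]{Popa}. Ioana, Spaas and Wiersma~\cite{ISW} point out that no free ergodic action of a Kazhdan group was known for which $\hh^2(\Gamma, L^0(X,\TT))$ is trivial, or just countable.

\medskip
We treat all ergodic actions of higher rank lattices, in the degrees below the rank. In this introduction, $G$ is either a connected simple Lie group with finite center or a simply connected almost simple group over a $p$-adic field, and its rank is $r\geq 2$. The group $\Gamma$ is any lattice in $G$. Theorems~\ref{thm:real} to~\ref{thm:circle} also hold for $\Gamma=G$, with Moore's measurable cohomology. An \emph{ergodic $\Gamma$-space} is always a standard probability space with an ergodic measure preserving action, and $\hc^\bu$ denotes continuous cohomology.

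For real coefficients, the answer does not depend on the action:

\begin{ithm}\label{thm:real}
For every ergodic $\Gamma$-space $X$, the natural map
$$\hc^q(G,\RR) \lra \hh^q\left(\Gamma, L^0(X,\RR)\right)$$
is bijective for $q<r$ and injective for $q=r$.
\end{ithm}

For instance, in degrees up to $n-2$, the real cohomology of any ergodic action of $\SL_n(\ZZ)$ is the exterior algebra on generators of degrees $5,9,13,\ldots$ For $p$-adic groups, it vanishes for $0<q<r$.

There is a counterpart for Hilbert bundles. A measurable cocycle $\alpha$ from $\Gamma\times X$ to the orthogonal group of a separable real Hilbert space $E$ defines an action on $L^0(X,E)$ by $(\gamma f)(\gamma x)=\alpha(\gamma,x)f(x)$.

\begin{ithm}\label{thm:bundle}
Let $X$ be an ergodic $\Gamma$-space and $\alpha$ a cocycle as above. If $L^0(X,E)$ has no non-zero invariant element, then $\hh^q(\Gamma, L^0(X,E))=0$ for all $q<r$.
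\end{ithm}

With circle coefficients the cohomology does depend on the action, already in degree one. It does so only through countable groups.

\begin{ithm}\label{thm:circle}
Let $X$ be an ergodic $\Gamma$-space and let $E$ be a second countable abelian Lie group, for instance $\TT$ or a countable discrete abelian group.
\begin{enumerate}[(i)]
\item For $q<r$, the map $\hh^q(\Gamma,E)\to \hh^q(\Gamma, L^0(X,E))$ has countable kernel and countable cokernel.\label{pt:count}
\item If $X$ is the inverse limit of a sequence of $\Gamma$-spaces $X_n$, then
$$\varinjlim \hh^q\left(\Gamma, L^0(X_n,E)\right) \lra \hh^q\left(\Gamma, L^0(X,E)\right)$$
is bijective for $q\leq r-2$ and injective for $q=r-1$.\label{pt:limit}
\end{enumerate}
\end{ithm}

Thus, for a profinite action $X=\varprojlim \Gamma/\Gamma_n$ and $q\leq r-2$, we have
$$\hh^q\left(\Gamma, L^0(X,\TT)\right)\ \cong\ \varinjlim \hh^q(\Gamma_n,\TT).$$
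In degree one, this is an instance of Ioana's superrigidity theorem~\cite{Ioana}. In degree two, Theorem~\ref{thm:circle} provides both kinds of examples sought in~\cite{ISW}.

\begin{icor}\label{cor:two}
Let $\Gamma<G$ be a lattice and suppose that $G$ is not a Lie group of Hermitian type.
\begin{enumerate}[(i)]
\item If $r\geq 3$, then $\hh^2(\Gamma, L^0(X,\TT))$ is countable for every ergodic $\Gamma$-space $X$.
\item If $r\geq 4$, then every ergodic $\Gamma$-space has a free ergodic extension $Y$ with $\hh^2(\Gamma, L^0(Y,\TT))=0$.
\end{enumerate}
\end{icor}

In particular, for $n\geq 4$, the orbit relation of a free ergodic action of $\SL_n(\ZZ)$ comes from only countably many Cartan inclusions, up to isomorphism.

\begin{rem}
The range in Theorem~\ref{thm:real} is optimal for $\Gamma=\SL_n(\ZZ)$. For a finite space $X=\Gamma/\Gamma_0$, the cohomology of the action is $\hh^\bu(\Gamma_0,\RR)$, and its dimension in degree $r=n-1$ is unbounded as $\Gamma_0$ varies~\cite{ANP}.

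Nor can the invariant measure be replaced by a quasi-invariant one. The real cohomology of the action of a simple Lie group $G$ on its Furstenberg boundary is that of a minimal parabolic subgroup, which is $\wedge^\bu\RR^r$ by~\cite[\S3]{Monod}.
\end{rem}

The difficulty is that $L^0(X,E)$ is not locally convex. Cochains cannot be averaged, and truncating a cocycle destroys the cocycle equation. We shall instead rescale the metric of $L^0(X,E)$ near zero and pass to a limit. This limit splits into two pieces. One comes from functions with small values and is a Hilbert space. The other comes from functions concentrated on small sets. It need not be a topological vector space, but its elements have a pointwise modulus and can be cut along measurable sets. Our main step, Theorem~\ref{thm:vanish}, is a vanishing theorem for all abelian groups with such a structure, under a decay condition on the representation in which the modulus takes its values. It concerns cocompact lattices. We pass from there to $G$, and then to all lattices, by a resolution which requires no integration.

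\medskip
\noindent
\textbf{On previous work.}
When $X$ is a point, Theorems~\ref{thm:real} and~\ref{thm:bundle} are known. They amount to the higher property~(T) of Bader and Sauer~\cite{BS1}; see~\cite{BS2} for a survey and for the earlier cases. Our proof does not use the filling estimates of Leuzinger and Young~\cite{LY}, on which their treatment of non-uniform lattices relies.

The closest result is due to Bader, Bader, Bader and Sauer~\cite{BBBS}, who prove vanishing below the rank for $L^p$-coefficients with $1\leq p<\infty$. This covers integrable cocycles. We take from them the plan of an induction over Levi subgroups through the opposition complex, and we take from~\cite{BS1} the use of ultrapowers to obtain closed ranges. The modules in these articles are Banach spaces. What is new here is a class of non-convex modules for which such an induction can be carried out, and the reduction of $L^0$ to that class. The resolution by measurable functions on the powers of a homogeneous space is used as in Monod's work on the Furstenberg boundary~\cite{Monod}. Finally, for finite $E$, Proposition~\ref{prop:small} below is an expansion property of the kind known for quotients of sufficiently thick buildings~\cite{EK}; compare also~\cite{GT}.

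\section{Notation and preliminaries}

By a \emph{semi-simple group} we mean either a connected semi-simple Lie group with finite center and without compact factors, or the group of points of a simply connected semi-simple group without anisotropic factors over a $p$-adic field. The trivial group is allowed. The group is \emph{simple} if it has exactly one almost simple factor.

Representations are continuous orthogonal representations on real Hilbert spaces, not necessarily separable. A representation is \emph{tempered} if its complexification is weakly contained in the regular representation. Weak containment is preserved by induction and by tensor products. Temperedness is preserved by restriction to closed subgroups and by tensoring with any representation; see~\cite[App.~E and~F]{BHV}.

We use four facts about a semi-simple group $G$ of rank $r$.

\begin{enumerate}
\item[(G1)] $G$ contains a cocompact lattice~\cite{Borel, BH}. Any such lattice acts properly and cocompactly on the symmetric space or building of $G$, and hence is of type $\mathrm{FP}_\infty$.
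\item[(G2)] If no almost simple factor of $G$ fixes a non-zero vector of a representation, then its matrix coefficients vanish at infinity~\cite{HM}.
\item[(G3)] If $G$ is simple and $r\geq 2$, then every representation without non-zero invariant vectors has a tempered tensor power~\cite{Cowling}; see also~\cite{Oh}.
\item[(G4)] The \emph{opposition complex} $O$ has for simplices the ordered pairs of opposite simplices of the Tits building of $G$. It has dimension $r-1$, and its reduced integral homology vanishes in all degrees $\leq r-2$~\cite{vH}.
\end{enumerate}

We order the vertices of each simplex of $O$ by their type; this order is preserved by $G$. The set $O_p$ of $p$-simplices is a finite union of orbits $G/L$, where $L$ is the intersection of two opposite parabolic subgroups. Such a Levi subgroup $L$ contains a central split torus $A$ of rank $p+1$ and a closed semi-simple subgroup $L'$ of rank $r-p-1$, and the homomorphism $L'\times A\to L$ has finite kernel and closed cocompact image. Therefore $L$ contains a cocompact lattice
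\begin{equation}\label{eq:Delta}
\Delta=\Lambda'\times\ZZ^{p+1}, \qquad\text{with $\Lambda'$ a cocompact lattice in $L'$.}
\end{equation}
Since $L$ is unimodular, $O_p$ carries an invariant Radon measure.

\medskip
A \emph{normed group} is an abelian group $W$ with a complete translation-invariant metric, written $\|v-w\|$. No homogeneity is assumed. A \emph{normed $\Lambda$-module} is a normed group with an action of $\Lambda$ by isometric automorphisms. A map to $W$ is called measurable if it is Borel with separable range. This defines $L^0(Z,W)$ and the normed group $L^2(Z,W)$ for a standard measure space $Z$, as well as $\lloc(Z,W)$ when $Z$ is locally compact.

The next lemma is a variant of the acyclicity lemma of~\cite[\S2]{Monod}.

\begin{lem}\label{lem:freeze}
Let $B$ be a standard $\sigma$-finite measure space and $\Omega$ a standard probability space. For any normed group $W$, the complex
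$$0\lra L^2(B,W)\lra L^2(B\times\Omega,W)\lra L^2(B\times\Omega^2,W)\lra\cdots$$
with the homogeneous differential in the variables from $\Omega$ is exact. The same holds with $L^0$ in place of $L^2$.
\end{lem}

\begin{proof}
Let $f$ be a cocycle on $B\times\Omega^{i+1}$, and let $f_\omega$ be obtained by giving the value $\omega$ to the first variable from $\Omega$. By Fubini's theorem, for a.e.\ $\omega$ the map $f_\omega$ belongs to the required space and $(df)_\omega$ vanishes a.e. Since $(df)_\omega=f-d(f_\omega)$, any such $f_\omega$ is a primitive of $f$.
\end{proof}

For a Polish $G$-module $M$, we write $\hh^\bu(G,M)$ for Moore's cohomology~\cite{Moore76}. We recall from that reference the isomorphism $L^0(Z,L^0(Z',M))\cong L^0(Z\times Z',M)$ (Thm.~1), the exactness of the functor $L^0(Z,\cdot)$ on Polish abelian groups (Prop.~9) and the Eckmann--Shapiro lemma for all closed subgroups (Thm.~6). Moreover $\hh^\bu(G,\RR)=\hc^\bu(G,\RR)$ by~\cite[Thm.~A]{AM}.

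\begin{prop}\label{prop:ss}
Let $\Lambda<G$ be a lattice and $\Omega=G/\Lambda$. There is a first quadrant spectral sequence
$$E_1^{p,q}=\hh^q\left(\Lambda, L^0(\Omega^p,M)\right)\ \Longrightarrow\ \hh^{p+q}(G,M),$$
coming from a bi-complex which is natural in the Polish $G$-module $M$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:freeze}, the modules $L^0(\Omega^{p+1},M)$ form a resolution of $M$. Consider the bi-complex of measurable cochains on $G$ with values in this resolution. Its total cohomology is $\hh^\bu(G,M)$, by the exactness of $L^0(G^q,\cdot)$. The Eckmann--Shapiro lemma identifies $\hh^q(G,L^0(\Omega^{p+1},M))$ with $E_1^{p,q}$.
\end{proof}

Let now $\Lambda$ be a group of type $\mathrm{FP}_\infty$ and fix a resolution of $\ZZ$ by finitely generated free $\ZZ\Lambda$-modules. For a normed $\Lambda$-module $W$, each cochain group is then a finite power of $W$, which we endow with the sum of the norms. The differentials $d$ are given by matrices over $\ZZ\Lambda$, so they are Lipschitz with constants independent of $W$. Cochains of degree $-1$ are zero.

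Fix a non-principal ultrafilter $\cU$ on the positive integers. Given normed $\Lambda$-modules $W_n$ and numbers $\eps_n>0$, the associated \emph{cone} $W_\infty$ is the group of sequences $(w_n)$ with $\sup_n\|w_n\|/\eps_n<\infty$, modulo those on which
$$\|(w_n)\|=\lim_\cU \|w_n\|/\eps_n$$
vanishes. It is again a normed $\Lambda$-module, and its cochain groups are the cones of the cochain groups. If all $W_n$ are equal to $W$, we speak of a \emph{cone of $W$}. For Hilbert spaces, dividing $w_n$ by $\eps_n$ identifies the cone with the usual ultraproduct $\prod_\cU W_n$.

\begin{lem}\label{lem:cone}
Let $q\geq 0$.
\begin{enumerate}[(i)]
\item Suppose that $\hh^q(\Lambda,\cdot)$ vanishes on all cones of $W$. Then there is $C$ such that every $(q+1)$-coboundary $c$ with values in $W$ has a primitive of norm at most $C\|c\|$.\label{pt:closed}
\item Let $\mathcal W$ be a family of normed $\Lambda$-modules. Suppose that $\hh^q(\Lambda,\cdot)$ vanishes on all cones formed with $W_n\in\mathcal W$ and $\eps_n\to0$. Then there are $\eps,C>0$ such that every $q$-cocycle $c$ with values in some $W\in\mathcal W$ and with $\|c\|\leq\eps$ has a primitive of norm at most $C\|c\|$.\label{pt:open}
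\end{enumerate}
\end{lem}

\begin{proof}
If~\eqref{pt:closed} fails, there are $q$-cochains $b_n$ whose distance $\eps_n$ to the cocycles satisfies $\eps_n>n\|db_n\|$. After subtracting cocycles we have $\|b_n\|\leq 2\eps_n$. Then $(b_n)$ is a cocycle in the cone, and hence it is of the form $(da_n)$. Thus $\|b_n-da_n\|<\eps_n$ for some $n$, contradicting the definition of $\eps_n$.

For~\eqref{pt:open}, we claim that there is $n$ such that every $q$-cocycle $c$ with $\|c\|\leq 1/n$ admits a cochain $b$ with
$$\|b\|\leq n\|c\| \quad\text{and}\quad \|c-db\|\leq\|c\|/2.$$
Otherwise, choose a counterexample $c_n$ for each $n$ and put $\eps_n=\|c_n\|>0$. In the cone, $(c_n)=(db_n)$ for a sequence with $\|b_n\|/\eps_n$ bounded. Then $b_n$ satisfies both inequalities for $\cU$-almost every $n$, a contradiction. Now apply the claim to $c$, then to $c-db$, and so on. By completeness, the resulting series converges to a primitive of norm at most $2n\|c\|$.
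\end{proof}

\section{Modules with a modulus}

An \emph{$L^2$-space} is a real Hilbert space $\cH=L^2(\nu)$ together with its pointwise order, where $\nu$ is an arbitrary measure. By Kakutani's representation theorem~\cite[Thm.~1.b.2]{LT}, ultraproducts of $L^2$-spaces are $L^2$-spaces, and so is $L^2(Z,\cH)$. Two elements $a,b$ are \emph{disjoint} if $|a|\wedge|b|=0$. Any subset $S\subseteq\cH$ determines an orthogonal decomposition
\begin{equation}\label{eq:band}
\cH=\cH'\oplus\cH''
\end{equation}
into closed order ideals, with positive projections. Here $\cH''$ consists of the elements disjoint from all of $S$, and $\cH'\supseteq S$ is the \emph{band} generated by $S$. Both are $L^2$-spaces.

The following is a version for abelian groups of Kantorovich's lattice-normed spaces~\cite{Kusraev}.

\begin{defn}
A \emph{modulus} on a normed group $W$ is a map $w\mapsto|w|$ to the positive cone of an $L^2$-space $\cH$ such that:
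\begin{enumerate}
\item[(M1)] $|{-w}|=|w|$ and $|v+w|\leq|v|+|w|$, and $\|w\|$ is the norm of $|w|$ in $\cH$;
\item[(M2)] if $|w|=a+b$ with $a,b\geq 0$ disjoint, then $w=u+v$ for some $u,v\in W$ with $|u|=a$ and $|v|=b$.
\end{enumerate}
When $W$ is a $\Lambda$-module, we also require that $\Lambda$ acts on $\cH$ by order-preserving orthogonal operators and that the modulus is equivariant.
\end{defn}

The basic example is $L^0(X,\RR)$, where the modulus of $f$ is the function $x\mapsto\min(1,|f(x)|)$ in $L^2(X)$.

\begin{lem}\label{lem:modulus}
Let $W$ have a modulus in $\cH$, and $W_n$ a modulus in $\cH_n$.
\begin{enumerate}[(i)]
\item Every decomposition~\eqref{eq:band} yields $W=W'\oplus W''$, where $W'$ and $W''$ consist of the elements with modulus in $\cH'$ and $\cH''$ respectively. These are normed groups with a modulus in $\cH'$ and $\cH''$. They are $\Lambda$-invariant if $S$ is.\label{pt:split}
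\item Every cone of the $W_n$ has a modulus in $\prod_\cU\cH_n$.\label{pt:ultra}
\item The pointwise modulus on $L^2(Z,W)$ is a modulus in $L^2(Z,\cH)$.\label{pt:L2}
\end{enumerate}
\end{lem}

\begin{proof}
By (M1), the modulus is a $1$-Lipschitz map and $W',W''$ are closed subgroups with trivial intersection. By (M2) they span $W$. This gives~\eqref{pt:split}.

For~\eqref{pt:ultra}, define the modulus of $w=(w_n)$ to be $(|w_n|/\eps_n)$. Only (M2) needs a proof. Suppose $|w|=a+b$ with $a\wedge b=0$ and choose representatives $a_n,b_n\geq 0$. Let $P_n$ be the projection onto the band generated by $(a_n-b_n)^+$. Both $a_n-P_na_n$ and $P_nb_n$ lie between $0$ and $a_n\wedge b_n$, whose norm tends to zero along $\cU$. Write $w_n=u_n+v_n$ with $|u_n|=P_n|w_n|$ and $|v_n|=(1-P_n)|w_n|$. Then $(u_n)$ has modulus $(P_n(a_n+b_n))=a$, and $(v_n)$ has modulus $b$.

For~\eqref{pt:L2}, we apply (M2) at each point of $Z$ and must check that the result is measurable. Consider two decompositions $w=u+v$ and $w'=u'+v'$ as in (M2), with data $a,b$ and $a',b'$. Then $|u-u'|$ is bounded by $a+a'$ and also by $|w-w'|+b+b'$. Since $a\wedge b=0$, it follows that
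$$|u-u'|\ \leq\ |w-w'|+(a+a')\wedge(b+b')\ \leq\ |w-w'|+|a-a'|+|b-b'|.$$
Thus $u$ is a well-defined Lipschitz function of $(w,a,b)$, which gives measurability.
\end{proof}

We say that $W$ is a \emph{module over $\cH$} in either of two cases: $W$ has a modulus in $\cH$, or $W=\cH$ is itself an orthogonal representation. In both cases, the cones of $W$ are modules over the ultrapower of $\cH$.

The next statement takes the place of the mean ergodic theorem.

\begin{prop}\label{prop:central}
Let $\Lambda$ be of type $\mathrm{FP}_\infty$ and let $W$ be a $\Lambda\times\langle z\rangle$-module over $\cH$ such that $z^n\to0$ weakly on $\cH$. Suppose that there is $C$ such that every $k$-coboundary $c$ of $\Lambda$ with values in $W$ has a primitive of norm at most $C\|c\|$. Then $z$ fixes no non-zero class in $\hh^k(\Lambda,W)$.
\end{prop}

For $k=0$, the assumption on coboundaries is void.

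\begin{proof}
Let $W_\infty$ be the cone of $W$ with $\eps_n=1$; it contains $W$ as the constant sequences. We claim that there is a decomposition into $\Lambda$-submodules
$$W_\infty=W'\oplus W''\quad\text{with}\quad W\subseteq W'\quad\text{and}\quad (z^nw)\in W''\ \text{ for all } w\in W.$$
If $W=\cH$, take $W'=W$ and its orthogonal complement. If $W$ has a modulus, apply Lemma~\ref{lem:modulus} to the band generated by $\cH$ in its ultrapower. For $a\geq0$ in $\cH$ we have
$$\big\|a\wedge z^n|w|\big\|^2\ \leq\ \big\langle a,z^n|w|\big\rangle\ \lra\ 0,$$
so that the modulus of $(z^nw)$ is disjoint from $\cH$. This proves the claim.

Let $c$ be a $k$-cocycle whose class is fixed by $z$. Then $c-z^nc=db_n$ with $\|b_n\|\leq2C\|c\|$. Hence $c-(z^nc)=db$ in $W_\infty$, where $b=(b_n)$. Projecting to $W'$, we find that $c$ is a coboundary in $W_\infty$. Therefore $c$ is a limit of coboundaries in $W$, and so it is the sum of a series of coboundaries with summable norms. Their primitives can be chosen with summable norms, and thus $c$ is a coboundary in $W$.
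\end{proof}

\section{The cohomology of a cocompact lattice}

Let $G$ be a semi-simple group of rank $r$ and $\Lambda<G$ a cocompact lattice. We call a representation $\cH$ of $\Lambda$ \emph{admissible} if $\Ind_\Lambda^G\cH$ has a tempered tensor power. A module over such an $\cH$ is called admissible as well.

Admissibility passes to weakly contained representations. An ultraproduct of representations of $\Lambda$ is weakly contained in their direct sum, because its diagonal coefficients are pointwise limits of theirs. In particular, \emph{all cones of an admissible module are admissible}.

\begin{thm}\label{thm:vanish}
If $W$ is an admissible $\Lambda$-module, then $\hh^q(\Lambda,W)=0$ for all $q<r$.
\end{thm}

We shall use two complexes of cochains on the opposition complex,
$$\lloc(O_\bu,W)\ \subseteq\ L^0(O_\bu,W).$$
The simplicial differential is defined on both, since null sets and local square-integrability on $G/L$ can be tested after lifting to $G$. We prove exactness for the larger complex and a vanishing result for the smaller one. This will be enough, because $W$ maps to the larger complex through the smaller one.

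\begin{lem}\label{lem:opp}
Let $r\geq1$. For every normed group $W$, the sequence
$$0\lra W\lra L^0(O_0,W)\lra\cdots\lra L^0(O_{r-1},W)$$
is exact.
\end{lem}

\begin{proof}
Let $O_{-1}$ be a point. We represent integral $p$-chains by elements of the locally compact second countable space
$$\Sigma_p=\bigsqcup_{m\geq 0}\left(\{\pm1\}\times O_p\right)^m.$$
The set of pairs $(s,t)\in\Sigma_p\times\Sigma_{p+1}$ such that $s=\partial t$ as chains is closed. Indeed, for given lengths and signs, this equation says that finitely many signed simplices cancel in pairs, which can happen in finitely many ways. The sections of this set are thus $\sigma$-compact, and it has a Borel uniformisation by the Arsenin--Kunugui theorem~\cite[18.18]{Kechris}. In view of (G4), we can therefore fill reduced $p$-cycles in a Borel manner for $p\leq r-2$. Starting from $h_{-2}=0$, let $h_p(\sigma)$ be the chosen filling of $\sigma-h_{p-1}(\partial\sigma)$. We obtain Borel maps $h_p\colon O_p\to\Sigma_{p+1}$ with
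$$\partial h_p+h_{p-1}\partial=\mathrm{id}\qquad(-1\leq p\leq r-2).$$
For every $g\in G$, the maps $h^g_p=gh_pg\inv$ satisfy the same identity.

Exactness at $W$ is clear. Let $0\leq p\leq r-2$ and let $\varphi\colon O_p\to W$ be a measurable map with $d\varphi=0$ a.e. Extending maps additively to chains, we have everywhere
$$\varphi-d\left(\varphi\circ h^g_{p-1}\right)=(d\varphi)\circ h^g_p.$$
It remains to find $g$ for which the right hand side vanishes a.e. For each $\tau\in O_p$, the chain $h_p(\tau)$ involves finitely many simplices, and so $d\varphi(gh_p(\tau))=0$ for a.e.\ $g$. The transformation $(g,\tau)\mapsto(g,g\tau)$ preserves the measure of $G\times O_p$. Hence $d\varphi(h_p^g(\sigma))=0$ for a.e.\ $(g,\sigma)$, and almost every $g$ will do.
\end{proof}

\begin{prop}\label{prop:Levi}
Assume Theorem~\ref{thm:vanish} for all groups of rank less than $r$. Let $W$ be an admissible $\Lambda$-module and $L$ the stabiliser of a $p$-simplex of $O$. Then
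$$\hh^j\left(\Lambda,\lloc(G/L,W)\right)=0\qquad\text{for all } j\leq r-p-1.$$
\end{prop}

\begin{proof}
Write $k=r-p-1$. Choose $\Delta=\Lambda'\times\ZZ^{p+1}$ as in~\eqref{eq:Delta} and let $\Theta=L/\Delta$, a compact space with an $L$-invariant probability measure. For $i\geq 0$ consider the $G$-space
$$Z_i=(G\times\Theta^{i+1})/L\ \cong\ (G\times\Theta^i)/\Delta$$
with its natural invariant measure. It maps properly onto $G/L$ with fibre $\Theta^{i+1}$. Omitting variables in the fibre gives a complex of $\Lambda$-modules
$$0\lra\lloc(G/L,W)\lra\lloc(Z_0,W)\lra\lloc(Z_1,W)\lra\cdots$$
This complex is exact. Indeed, a Borel section of $G\to G/L$ identifies $Z_i$ with $G/L\times\Theta^{i+1}$ as a measure space over $G/L$. Choose a locally finite partition of $G/L$ into relatively compact Borel sets $B$. Our complex is then the product over all $B$ of the complexes of Lemma~\ref{lem:freeze}. It therefore suffices to prove that $\hh^j(\Lambda,\lloc(Z_i,W))$ vanishes for all $i$ and all $j\leq k$.

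To this end we exchange the roles of $\Lambda$ and $\Delta$. The product $\Lambda\times\Delta$ acts on $N=\lloc(G\times\Theta^i,W)$ by
$$\left((\lambda,\delta)f\right)(g,\theta)=\lambda f(\lambda\inv g\delta,\delta\inv\theta),$$
and $\lloc(Z_i,W)=N^\Delta$. Each of the two discrete groups has a Borel fundamental domain in $G$ whose translates form a locally finite family. Thus, for each of them, $N$ is co-induced from the trivial subgroup and hence acyclic. The two Hochschild--Serre spectral sequences give
$$\hh^j(\Lambda,N^\Delta)\ \cong\ \hh^j(\Lambda\times\Delta,N)\ \cong\ \hh^j(\Delta,N^\Lambda).$$

Let $W$ be a module over the admissible representation $\cH$ and put $\pi=\Ind_\Lambda^G\cH$. Since $\Lambda$ is cocompact, $N^\Lambda$ is the normed group $L^2(D\times\Theta^i,W)$, where $D$ is a relatively compact fundamental domain for $\Lambda$. By Lemma~\ref{lem:modulus}\eqref{pt:L2}, or directly when $W=\cH$, it is a $\Delta$-module over
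$$\widetilde\cH=\lloc(G\times\Theta^i,\cH)^\Lambda\ \cong\ \pi\otimes L^2(\Theta^i).$$
The representation of $L'$ induced from $\widetilde\cH|_{\Lambda'}$ is $\pi|_{L'}\otimes L^2(\Theta^i)\otimes L^2(L'/\Lambda')$. It has a tempered tensor power because $\pi$ does. So $N^\Lambda$ is admissible for the lattice $\Lambda'$ of $L'$, and so are its cones. As $L'$ has rank $k<r$, the cohomology of $\Lambda'$ vanishes on all these modules in degrees less than $k$. By the Hochschild--Serre spectral sequence, $\hh^j(\Delta,N^\Lambda)=0$ for $j<k$ and
$$\hh^k(\Delta,N^\Lambda)\ \cong\ \hh^k(\Lambda',N^\Lambda)^{\ZZ^{p+1}}.$$

We show that this last group vanishes by applying Proposition~\ref{prop:central} to $\Lambda'$ and to a non-trivial element $z$ of $\ZZ^{p+1}$. When $k\geq1$, the assumption on $k$-coboundaries holds by Lemma~\ref{lem:cone}\eqref{pt:closed} with $q=k-1$. Next, the almost simple factors of $G$ are non-amenable, so they fix no non-zero vector in a tempered representation, and hence none in $\pi$. Since $z^n$ tends to infinity in $G$, it tends weakly to zero on $\pi$ by (G2), and therefore also on $\widetilde\cH$.
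\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
We argue by induction on $r$; for $r=0$ there is nothing to prove. Let $q<r$ and consider the maps to hypercohomology
$$\hh^q(\Lambda,W)\lra\mathbf{H}^q\left(\Lambda,\lloc(O_\bu,W)\right)\lra\mathbf{H}^q\left(\Lambda,L^0(O_\bu,W)\right).$$
By Lemma~\ref{lem:opp}, the mapping cone of $W\to L^0(O_\bu,W)$ has cohomology only in degree $r-1$. Its hypercohomology thus vanishes in degree $q-1$, and the composite map above is injective. On the other hand, the middle term is filtered by subquotients of the groups $\hh^{q-p}(\Lambda,\lloc(O_p,W))$. They vanish by Proposition~\ref{prop:Levi}, since $q-p\leq r-p-1$.
\end{proof}

\section{Modules of measurable functions}

From now on, $G$ is simple of rank $r\geq2$ and $\Lambda<G$ is a fixed cocompact lattice. A \emph{coefficient system} $(X,E)$ consists of an ergodic $G$-space $X$ together with one of the following:
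\begin{itemize}
\item a separable Hilbert space $E$ with an orthogonal cocycle on $G\times X$ (the \emph{Hilbert case});
\item a second countable abelian Lie group $E$ with the trivial cocycle (the \emph{Lie case}).
\end{itemize}
In the Hilbert case, let $\exp\colon\mathfrak e\to E$ be the identity of $E$. In the Lie case, let it be the exponential map, and choose a Euclidean norm on the Lie algebra $\mathfrak e$ for which the non-zero elements of the kernel have norm at least $2$. In both cases, put
$$|e|=\min\big(1,\ \inf\{\|u\| : \exp u=e\}\big)\qquad(e\in E).$$
This defines a complete invariant metric inducing the topology of $E$, and $\exp$ is a norm-preserving bijection between the open unit balls.

The Polish $G$-module $V=L^0(X,E)$ is then a normed $\Lambda$-module with the modulus $x\mapsto|f(x)|$ in $L^2(X)$. We also consider the representation $U=L^2(X,\mathfrak e)$ of $G$. By ergodicity, the elements of $V^G$ and of $U^G$ have constant pointwise norm, and $\exp$ identifies the open unit balls of these two groups. In the Hilbert case $V^G=U^G$ is a Hilbert space, and in the Lie case $V^G=E$. We study the module
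$$Q(X,E)=V/V^G,$$
endowed with the quotient norm.

\begin{prop}\label{prop:small}
There are $\eps,C>0$ with the following property. For every coefficient system and every $q<r$, every $q$-cocycle $c$ of $\Lambda$ with values in $Q(X,E)$ and with $\|c\|\leq\eps$ has a primitive of norm at most $C\|c\|$.
\end{prop}

\begin{proof}
We start with an observation: if $\rho_n$ are representations of $G$ without non-zero invariant vectors, then the $\Lambda$-representation $\prod_\cU\rho_n$ is admissible. Indeed, it is weakly contained in the restriction of $\rho=\bigoplus_n\rho_n$. This restriction induces to $\rho\otimes L^2(G/\Lambda)$, which has a tempered tensor power by (G3).

Consider coefficient systems $(X_n,E_n)$ with their modules $V_n,U_n,Q_n$, and let $\eps_n\to0$. By Lemma~\ref{lem:cone}\eqref{pt:open} and Theorem~\ref{thm:vanish}, it suffices to show that the cone $Q_\infty$ is isomorphic, as an abstract $\Lambda$-module, to a sum of two admissible modules. By the definition of the quotient norm, $Q_\infty=V_\infty/I$, where $I$ is the cone of the groups $V_n^G$.

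The cone $V_\infty$ has a modulus in $\cH=\prod_\cU L^2(X_n)$. Let $\cH=\cH'\oplus\cH''$ be the decomposition in which $\cH'$ is the band generated by the constant function $\mathbf 1$. Let $V_\infty=V'\oplus V''$ be the corresponding $\Lambda$-invariant decomposition. Since $\cH''$ is orthogonal to $\mathbf 1$, it is contained in $\prod_\cU L^2_0(X_n)$, where $L^2_0$ denotes the functions of mean zero. Thus $V''$ is admissible.

We claim that $V'$ is a Hilbert space. Let $K\subseteq\prod_\cU U_n$ be the closure of the subspace of all $(u_n)$ with $\sup_n\|u_n\|_\infty<\infty$. For such a sequence and $n$ large, the modulus of $\exp(\eps_nu_n)$ is $\eps_n$ times the pointwise norm of $u_n$. Therefore
$$(u_n)\longmapsto\big(\exp(\eps_nu_n)\big)$$
extends to an isometric homomorphism of $\Lambda$-modules $\Phi\colon K\to V'$. Its image is closed, and we show that it is dense. Let $f=(f_n)\in V'$ and $a_n=|f_n|/\eps_n$. Given $m>0$, let $f^m$ be obtained by replacing $f_n$ with zero on the set where $a_n>2m$. Then $f^m$ is in the image of $\Phi$, because $2m\eps_n<1$ for $n$ large. On that set we have $a_n\leq2(a_n-m)$, whence
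$$|f-f^m|\ \leq\ 2\left(|f|-m\mathbf 1\right)^+.$$
The right hand side tends to zero as $m\to\infty$, since $|f|$ lies in the band generated by $\mathbf 1$. So $\Phi$ is an isomorphism, as claimed.

Finally, since invariant elements have constant pointwise norm, $K$ contains $K_0=\prod_\cU U_n^G$ and $\Phi(K_0)=I$. We conclude that
$$Q_\infty\ \cong\ (K\ominus K_0)\oplus V''.$$
The first summand is a subrepresentation of $\prod_\cU(U_n\ominus U_n^G)$, and hence it is admissible too.
\end{proof}

To treat both cases at once, call an abelian group \emph{negligible} if it is zero in the Hilbert case, and if it is countable in the Lie case. This property passes to subgroups, quotients and extensions.

\begin{cor}\label{cor:Lambda}
$\hh^q(\Lambda,Q(X,E))$ is negligible for all $q<r$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:small}, the coboundaries form an open subgroup of the group of $q$-cocycles. The latter is separable, so the quotient is countable. In the Hilbert case the group of cocycles is a real topological vector space, hence connected, and the quotient is zero.
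\end{proof}

\begin{cor}\label{cor:limit}
In the Lie case, suppose that $X$ is the inverse limit of $G$-spaces $X_n$. Then
$$\varinjlim\hh^q\left(\Lambda,L^0(X_n,E)\right)\lra\hh^q\left(\Lambda,L^0(X,E)\right)$$
is bijective for $q\leq r-2$ and injective for $q=r-1$.
\end{cor}

\begin{proof}
Since $\Lambda$ is of type $\mathrm{FP}_\infty$, the left hand side is the cohomology of $\bigcup_n L^0(X_n,E)$. The statement thus means that the quotient of $L^0(X,E)$ by this union has no cohomology in degrees $\leq r-2$. This quotient is unchanged if we first divide by the constants. So we can work instead with the modules $Q_n=Q(X_n,E)$, which embed isometrically into $Q=Q(X,E)$ with dense union.

Let $q<r$ and let $c$ be a $q$-cocycle in $Q_n$ with $c=db$ in $Q$. Approximate $b$ by a cochain $b'$ in some $Q_m$ with $m\geq n$. Then $c-db'=d(b-b')$ is a small cocycle in $Q_m$. It is a coboundary in $Q_m$ by Proposition~\ref{prop:small}, whose constants do not depend on $m$. This proves injectivity.

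Let now $q\leq r-2$ and let $c$ be a $q$-cocycle in $Q$. Given a small $\eta>0$, choose $c'$ in some $Q_m$ with $\|c-c'\|\leq\eta$. Then $dc'$ is a cocycle of degree $q+1<r$ and of norm $O(\eta)$. Hence $dc'=db$ for some $b$ in $Q_m$ of norm $O(\eta)$. The cocycle $c'-b$ takes values in $Q_m$ and is at distance $O(\eta)$ from $c$, so it is cohomologous to $c$ when $\eta$ is small enough.
\end{proof}

\section{Proof of the theorems}

We first pass from $\Lambda$ to $G$. Let $\Omega=G/\Lambda$. By (G2), the coefficients of $L^2_0(\Omega)$ vanish at infinity. The same then holds for $L^2_0(\Omega^p)\otimes\rho$, for any $p$ and any representation $\rho$. Consequently, if $(X,E)$ is a coefficient system, then $\Omega^p\times X$ is ergodic and the invariant elements of $L^0(\Omega^p\times X,E)$ are those of $L^0(X,E)$.

\begin{prop}\label{prop:G}
$\hh^n(G,Q(X,E))$ is negligible for all $n<r$.
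\end{prop}

\begin{proof}
Write $Q=Q(X,E)=V/V^G$. By Proposition~\ref{prop:ss}, it suffices to show that $\hh^q(\Lambda,L^0(\Omega^p,Q))$ is negligible when $p+q<r$. For $p=0$, this is Corollary~\ref{cor:Lambda}.

Let $p\geq1$. Apply the exact functor $L^0(\Omega^p,\cdot)$ to $0\to V^G\to V\to Q\to0$ and divide the first two terms by their common group of invariants $V^G$. We obtain the exact sequence
$$0\lra Q(\Omega^p,V^G)\lra Q(\Omega^p\times X,E)\lra L^0(\Omega^p,Q)\lra0,$$
where $(\Omega^p,V^G)$, with the trivial cocycle, is a coefficient system of the same kind as $(X,E)$. Since $q+1<r$, Corollary~\ref{cor:Lambda} applies to the middle term in degree $q$ and to the left term in degree $q+1$. The long exact sequence gives the result.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:real}, \ref{thm:bundle} and~\ref{thm:circle} for $\Gamma=G$]
Theorem~\ref{thm:bundle} is the case $V^G=0$ of Proposition~\ref{prop:G}. Theorems~\ref{thm:real} and~\ref{thm:circle}\eqref{pt:count} follow from that proposition and the long exact sequence associated to
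$$0\lra E\lra L^0(X,E)\lra Q(X,E)\lra0,$$
where for Theorem~\ref{thm:real} we regard $E=\RR$ as a Hilbert space.

For Theorem~\ref{thm:circle}\eqref{pt:limit}, consider the bi-complexes of Proposition~\ref{prop:ss} for the modules $L^0(X_n,E)$. Their direct limit maps to the bi-complex for $L^0(X,E)$. By Corollary~\ref{cor:limit} applied to $\Omega^p\times X$, this map is bijective on $E_1^{p,q}$ for $q\leq r-2$ and injective for $q=r-1$, for every $p$. The first page of its mapping cone thus vanishes for $q\leq r-2$. Hence the mapping cone has no cohomology in total degrees $\leq r-2$, as required.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:real}, \ref{thm:bundle} and~\ref{thm:circle} for a lattice $\Gamma$]
Let $\widehat X=(G\times X)/\Gamma$ be the induced ergodic $G$-space, with the induced cocycle in the case of Theorem~\ref{thm:bundle}. Then $L^0(\widehat X,E)$ is the $G$-module induced from $L^0(X,E)$ in Moore's sense, so that
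$$\hh^\bu\left(\Gamma,L^0(X,E)\right)\ \cong\ \hh^\bu\big(G,L^0(\widehat X,E)\big).$$
This holds whether or not $\Gamma$ is cocompact. The isomorphism is natural in $X$ and, for trivial cocycles, compatible with the maps from $\hh^\bu(G,E)$. Theorems~\ref{thm:real}, \ref{thm:bundle} and~\ref{thm:circle}\eqref{pt:limit} follow. For Theorem~\ref{thm:circle}\eqref{pt:count}, consider
$$\hh^q(G,E)\lra\hh^q(\Gamma,E)\lra\hh^q\left(\Gamma,L^0(X,E)\right).$$
The first map and the composite have countable kernel and cokernel, by the case of the $G$-spaces $G/\Gamma$ and $\widehat X$ respectively. The same then holds for the second map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
The assumption on $G$ means that $\hc^2(G,\RR)=0$. Since $r\geq3$, Theorem~\ref{thm:real} for the one-point space gives $\hh^2(\Gamma,\RR)=0$. The lattice $\Gamma$ is finitely presented, so $\hh_2(\Gamma,\ZZ)$ is finite, and so is its dual $\hh^2(\Gamma,\TT)$. The first statement now follows from Theorem~\ref{thm:circle}\eqref{pt:count}.

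For the second statement, we first show that any given class in $\hh^2(\Gamma,L^0(X,\TT))$ vanishes on some ergodic extension of $X$. In homogeneous form, the class is represented by an equivariant measurable map $c\colon X\to\TT^{\Gamma^3}$ with $d(c(x))=0$. Consider the $\Gamma$-space
$$X'=\left\{(x,b)\in X\times\TT^{\Gamma^2} : db=c(x)\right\}.$$
Its fibre over $x$ contains $c(x)(1,\cdot,\cdot)$ and is a coset of the compact group $\ker d$. The Haar measures of the fibres thus define an invariant probability measure on $X'$. Since $X$ is ergodic, almost every ergodic component of this measure projects onto the measure of $X$. On any such component, $(x,b)\mapsto b$ is a primitive of $c$.

Let now $X_0$ be the product of the given ergodic $\Gamma$-space with a non-atomic Bernoulli shift; it is free and ergodic. We construct successive ergodic extensions $X_{n+1}\to X_n$, each of which annihilates one chosen class. By the first statement, all the groups $\hh^2(\Gamma,L^0(X_n,\TT))$ are countable. A diagonal enumeration therefore ensures that every class of every $X_n$ vanishes on some later $X_m$. The inverse limit $Y$ of the $X_n$ is free and ergodic. Since $2\leq r-2$, Theorem~\ref{thm:circle}\eqref{pt:limit} gives $\hh^2(\Gamma,L^0(Y,\TT))=0$.
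\end{proof}

\begin{thebibliography}{BBBS26}

\bibitem[AM13]{AM}
Tim Austin and Calvin~C. Moore, \emph{Continuity properties of measurable group cohomology}, Math. Ann. \textbf{356} (2013), 885--937.

\bibitem[ANP15]{ANP}
Grigori Avramidi and T.~T\^am Nguyen-Phan, \emph{Flat cycles in the homology of $\Gamma\backslash\mathrm{SL}_m\mathbf{R}/\mathrm{SO}(m)$}, Comment. Math. Helv. \textbf{90} (2015), 645--666.

\bibitem[BBBS26]{BBBS}
Saar Bader, Shaked Bader, Uri Bader, and Roman Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, preprint, arXiv:2609.24951.

\bibitem[BH78]{BH}
Armand Borel and G\"unter Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. \textbf{298} (1978), 53--64.

\bibitem[BHV08]{BHV}
Bachir Bekka, Pierre de~la Harpe, and Alain Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

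\bibitem[Bor63]{Borel}
Armand Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem[BS23]{BS1}
Uri Bader and Roman Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, preprint, arXiv:2308.06517.

\bibitem[BS25]{BS2}
Uri Bader and Roman Sauer, \emph{Higher property T and below-rank phenomena of lattices}, preprint, arXiv:2511.20192.

\bibitem[Cow79]{Cowling}
Michael Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Analyse harmonique sur les groupes de Lie II, Lecture Notes in Math., vol.~739, Springer, 1979, pp.~132--178.

\bibitem[EK16]{EK}
Shai Evra and Tali Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, Proceedings of the 48th ACM Symposium on Theory of Computing, 2016, pp.~36--48.

\bibitem[FM77]{FM}
Jacob Feldman and Calvin~C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. I, II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 289--324 and 325--359.

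\bibitem[GT24]{GT}
Lukas Gohla and Andreas Thom, \emph{High-dimensional expansion and soficity of groups}, preprint, 2024.

\bibitem[Hey03]{vH}
Anja von Heydebreck, \emph{Homotopy properties of certain complexes associated to spherical buildings}, Israel J. Math. \textbf{133} (2003), 369--379.

\bibitem[HM79]{HM}
Roger~E. Howe and Calvin~C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem[Ioa11]{Ioana}
Adrian Ioana, \emph{Cocycle superrigidity for profinite actions of property (T) groups}, Duke Math. J. \textbf{157} (2011), 337--367.

\bibitem[ISW20]{ISW}
Adrian Ioana, Pieter Spaas, and Matthew Wiersma, \emph{Cohomological obstructions to lifting properties for full group C$^*$-algebras}, arXiv:2006.01874.

\bibitem[Kec95]{Kechris}
Alexander~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol.~156, Springer, 1995.

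\bibitem[Kus00]{Kusraev}
Anatoly~G. Kusraev, \emph{Dominated operators}, Kluwer, 2000.

\bibitem[LT79]{LT}
Joram Lindenstrauss and Lior Tzafriri, \emph{Classical Banach spaces II. Function spaces}, Springer, 1979.

\bibitem[LY21]{LY}
Enrico Leuzinger and Robert Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. (2) \textbf{193} (2021), 733--792.

\bibitem[Mon22]{Monod}
Nicolas Monod, \emph{The cohomology of semi-simple Lie groups, viewed from infinity}, Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022), 144--159.

\bibitem[Moo76]{Moore76}
Calvin~C. Moore, \emph{Group extensions and cohomology for locally compact groups. III}, Trans. Amer. Math. Soc. \textbf{221} (1976), 1--33.

\bibitem[Moo82]{Moore82}
Calvin~C. Moore, \emph{Ergodic theory and von Neumann algebras}, Operator algebras and applications, Part~2, Proc. Sympos. Pure Math., vol.~38, Amer. Math. Soc., 1982, pp.~179--226.

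\bibitem[Oh02]{Oh}
Hee Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002), 133--192.

\bibitem[Pop07]{Popa}
Sorin Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007), 243--295.

\bibitem[Sch81]{Schmidt}
Klaus Schmidt, \emph{Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 223--236.

\bibitem[Zim81]{Zimmer}
Robert~J. Zimmer, \emph{On the cohomology of ergodic actions of semisimple Lie groups and discrete subgroups}, Amer. J. Math. \textbf{103} (1981), 937--951.

\end{thebibliography}

\end{document}
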